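\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}

\renewcommand\d{\partial}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\eps{\varepsilon}
\newcommand\DD{\mathbb D}
\newcommand\EE{\mathbb E}
\newcommand\FF{\mathbb F}
\newcommand\II{\mathbb I}
\newcommand\bA{\mathbb A}
\newcommand\bB{\mathbb B}
\newcommand\bL{\mathbb L}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\fa{\mathfrak a}
\newcommand\fm{\mathfrak m}
\newcommand\fq{\mathfrak q}
\newcommand\dz{\mathsf d}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
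\newtheorem{lemma}[theorem]{Lemma}

\title{Nonlinear stability of roll waves of the free-surface Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nonlinear stability theory of roll waves has been developed for reduced models of film flow, such as the St.~Venant equations. Here we establish it for the system that these models approximate: the two-dimensional incompressible Navier--Stokes equations on an incline, with a free surface and surface tension. We prove first that a diffusively spectrally stable periodic wave, of any amplitude and at any Reynolds number, is asymptotically stable in the space-modulated sense under localized perturbations on the whole line. We prove next that such waves exist. For every liquid, every sufficiently thin film falling down a vertical wall carries a band of spectrally, hence nonlinearly, stable periodic waves, although the flat film is unstable. The second result follows from a quantitative reduction of the full Floquet spectrum to that of the Korteweg--de Vries/Kuramoto--Sivashinsky equation, and uses Barker's rigorous evaluation of the stability index of that equation.
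\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

Planar flow of a viscous film down an incline is governed, in nondimensional form, by
\begin{equation}\label{ns}
\begin{aligned}
R(u_t+u\cdot\nabla u)-\Delta u+\nabla p&=2e_1,\qquad \operatorname{div}u=0&&\text{for }0<y<h(x,t),\\
(2\DD u-p)\,n&=(\sigma\kappa-2\gamma h)\,n&&\text{at }y=h(x,t),\\
u&=0&&\text{at }y=0,\\
h_t+\d_x\textstyle\int_0^hu_1\,dy&=0 .
\end{aligned}
\end{equation}
Here $x\in\R$ is distance along the plane, $h$ is the thickness of the film, $u$ is the velocity, $\DD u$ is the symmetric part of $\nabla u$, and $p$ is the pressure less its hydrostatic part. The outer normal is $n$, and $\kappa=(h_x/\sqrt{1+h_x^2})_x$ is the curvature. The parameter $\gamma\ge0$ is the cotangent of the angle of inclination, and
$$
R=\frac{g h_*^3}{2\nu^2}>0,\qquad \sigma=\frac{2\mathcal T}{\varrho g h_*^2}>0,
$$
where $h_*$ is a reference thickness, $g$ the component of gravity along the plane, $\nu$ the kinematic viscosity, $\varrho$ the density and $\mathcal T$ the surface tension. On a vertical wall, $\gamma=0$ and
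\begin{equation}\label{Ka}
\sigma^3R^2=2\,\mathrm{Ka}^3,
\end{equation}
where the Kapitza number $\mathrm{Ka}=\mathcal T/(\varrho g^{1/3}\nu^{4/3})$ depends on the liquid but not on the thickness.

The flat, or Nusselt, film $h=1$, $u=(2y-y^2,0)$ is unstable to long waves when $R>5\gamma/4$, and so at every Reynolds number on a vertical wall \cite{Ben,Y}. What one sees in its place, as in the experiments of Kapitza and Kapitza \cite{KK}, are {\it roll waves}, that is, periodic traveling waves
\begin{equation}\label{wave}
h=\bar h(x-ct),\qquad u=ce_1+\bar u(x-ct,y).
\end{equation}
The basic question about these waves is whether they are stable.

For reduced models there is a detailed answer. For the viscous St.~Venant equations, Johnson, Zumbrun and Noble \cite{JZN} showed that diffusive spectral stability, in the sense going back to Schneider \cite{S}, implies nonlinear stability under a condition on the slope of the profile. Johnson, Noble, Rodrigues and Zumbrun \cite{JNRZ1} gave a general theory of space-modulated stability, and Rodrigues and Zumbrun \cite{RZ1} removed the slope condition by a weighted damping estimate, so covering waves of all amplitudes; see \cite{RZ2} for linear damping in the inviscid case. The spectral hypotheses were verified for the Korteweg--de Vries/Kuramoto--Sivashinsky equation (KdV-KS) near its KdV limit in \cite{JNRZ2,B}, following \cite{BN}, and were transferred to the St.~Venant equations near onset in \cite{BJNRZ}.

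Much less is known for \eqref{ns}. Nonlinear stability of the flat film in its stable regime is proved in \cite{NTW} for periodic and in \cite{U} for localized perturbations. Periodic waves have been obtained by Hopf bifurcation \cite{NTY} and recently by global bifurcation \cite{AW}; see \cite{ST,BaNg} for other traveling waves of viscous free-boundary flow. To our knowledge, no roll wave of \eqref{ns} has been shown to be stable on the line, even spectrally, nor has spectral stability been shown to be sufficient. Neither fact can be inferred from a long-wave approximation on a finite time scale.

In this paper we prove both.

\smallskip
{\it For all $R>0$, $\sigma>0$ and $\gamma\ge0$, every diffusively spectrally stable roll wave of \eqref{ns} is nonlinearly stable. Small localized perturbations, of any mass, decay like $t^{-1/4}$ up to a slowly varying phase} (Theorem~\ref{t:nonlinear}).

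\smallskip
{\it For every Kapitza number and every sufficiently small Reynolds number, the vertical film carries diffusively spectrally stable, hence nonlinearly stable, roll waves} (Theorem~\ref{t:vertical} and Corollary~\ref{c:kapitza}).

\smallskip
The first result rests on a resolvent bound of maximal regularity type around an arbitrary wave, and on a choice of modulated unknowns for which conservation of mass is exactly linear. For the second, we eliminate the velocity and compare the resulting nonlocal eigenvalue problem with that of KdV-KS. For a fixed liquid the long-wave limit and the KdV limit are reached together, and the margin of stability tends to zero. The comparison must therefore be quantitative, and it must cover all frequencies. The facts about KdV-KS that we import are listed in Proposition~\ref{p:kdv}. Their published proof is in part computer-assisted; we use no further numerics.

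Sections \ref{s:prelim} and \ref{s:hf} contain the formulation and the resolvent bound. Section~\ref{s:stab} treats nonlinear stability and Section~\ref{s:vertical} the vertical film. We discuss what is left open in Section~\ref{s:discussion}.

\section{Preliminary observations}\label{s:prelim}

By a roll wave we mean a smooth solution \eqref{wave} of period $\Xi$ with $\bar h$ positive and nonconstant. We pass to the frame of the wave, in which it is steady and $u=-ce_1$ at the wall. We write $u=\nabla^\perp\Psi=(\Psi_y,-\Psi_x)$, with $\Psi=0$ and $\Psi_y=-c$ at $y=0$. A subscript $\Gamma$ denotes the trace on the free surface, viewed as a function of $x$, and $\tau$ is the unit tangent with $\tau_1>0$.

To eliminate the pressure, test the momentum equation with $\nabla^\perp\chi$, where $\chi=0$ at $y=0$, and use
\begin{equation}\label{press}
\iint\nabla p\cdot\nabla^\perp\chi+\int p_\Gamma\,\d_x\chi_\Gamma\,dx=0 .
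\end{equation}
Then \eqref{ns} is equivalent to the vanishing of the residuals
\begin{equation}\label{res}
\begin{aligned}
\cF_1(\chi)&=\iint\big(R(u_t+u\cdot\nabla u)-\Delta u-2e_1\big)\cdot\nabla^\perp\chi
-\int\big(2n\cdot\DD u\,n-\sigma\kappa+2\gamma h\big)\,\d_x\chi_\Gamma\,dx,\\
\cF_2&=2\tau\cdot\DD u\,n,\qquad\qquad \cF_3=h_t+\d_x\Psi_\Gamma .
\end{aligned}
\end{equation}
If we add to $\cF_1$ the identity \eqref{press} for a smooth extension of the pressure $\bar p$ of the wave, both integrands vanish at the wave. Hence the linearization of \eqref{res}, acting on a perturbation $U=(\phi,\eta)$ of $(\Psi,h)$, with $v=\nabla^\perp\phi$, is
\begin{equation}\label{lin}
\begin{aligned}
(\cL U)_1(\chi)&=\iint\big(R(v_t+\bar u\cdot\nabla v+v\cdot\nabla\bar u)-\Delta v\big)\cdot\nabla^\perp\chi\\
&\qquad-\int\big(2n\cdot\DD v\,n-\sigma(a\eta_x)_x+c_1\eta\big)\,\d_x\chi_\Gamma\,dx,\\
(\cL U)_2&=2\tau\cdot\DD v\,n+c_2\eta+c_3\eta_x,\qquad\quad
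(\cL U)_3=\eta_t+\d_x(\phi_\Gamma+\bar u_1\eta).
\end{aligned}
\end{equation}
It is posed on $0<y<\bar h(x)$, with coefficients, evaluated at the surface,
$$
a=(1+\bar h_x^2)^{-3/2},\quad c_1=2\gamma+2n\cdot\DD\bar u_y\,n-\bar p_y,\quad
c_2=2\tau\cdot\DD\bar u_y\,n,\quad c_3=\frac{4\,n\cdot\DD\bar u\,n}{1+\bar h_x^2}.
$$
This computation uses only $\cF_1=\cF_2=0$. For a roll wave, the translation mode $\bar U'=(\bar\Psi_x,\bar h_x)$ satisfies $\cL\bar U'=0$. Since $\bar\Psi_\Gamma$ is constant, it carries no flux:
\begin{equation}\label{noflux}
(\bar\Psi_x)_\Gamma+\bar u_1\bar h_x=0 .
\end{equation}

We identify the fluid domain with a strip through $z=y/\bar h(x)$, and write $\d$ for the $x$-derivative at fixed $z$. Sobolev norms are $\|\cdot\|_s$ in the strip and $|\cdot|_s$ on the surface. The subscript in $H^s_b$ imposes $\phi=0$ at $z=0$ if $s=1$, and $\phi=\phi_z=0$ there if $s=2,3$. In the strip, $H^{-1}$ is the dual of $H^1_b$. We write $\la k\ra=(1+|k|^2)^{1/2}$, and $[f]$ for the mean of a periodic function. We shall use the smoothing extension, of the kind introduced by Beale \cite{Be},
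\begin{equation}\label{ext}
(E\eta)(x,z)=\beta(z)\int\rho(s)\,\eta(x+(1-z)s)\,ds .
\end{equation}
Here $\rho\in C_c^\infty$ has integral one, and $\beta$ is smooth, vanishes near $0$ and equals $1$ near $1$. Then $(E\eta)_\Gamma=\eta$, $E$ commutes with $\d$, and by Plancherel's theorem $E$ maps $H^{s-1/2}$ to $H^s$ for integers $s\geq1$.

Replacing $\d_t$ by $\lambda$, applying $\cL$ to $e^{i\xi x}U$ and testing with $e^{-i\xi x}\chi$, where $U$ and $\chi$ are $\Xi$-periodic, we obtain the Bloch symbols
$$
T(\lambda,\xi)=\lambda T_1(\xi)+T_0(\xi):\ H^3_b\times H^{5/2}\longrightarrow H^{-1}\times H^{1/2}\times H^{3/2}.
$$
They are polynomial in $\xi$, and $T_1$ is compact. In the rest of this section and in the next, $\xi\in[-\pi/\Xi,\pi/\Xi]$. There we keep the factor $e^{i\xi x}$ in the unknowns, integrate over one period and conjugate the test functions.

The principal part of the first two equations is the Stokes operator
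$$
\cV_\mu\phi=\Big(\chi\mapsto\iint(\mu v-\Delta v)\cdot\nabla^\perp\bar\chi-\int2n\cdot\DD v\,n\ \d_x\bar\chi_\Gamma\,dx\ ,\quad 2\tau\cdot\DD v\,n\Big).
$$
Set $\fm(\phi,\chi)=\iint\nabla\phi\cdot\nabla\bar\chi$ and $\fa(\phi,\chi)=2\iint\DD\nabla^\perp\phi:\DD\nabla^\perp\bar\chi$. By Green's formula, for $\phi\in H^3_b$ the equation $\cV_\mu\phi=(f_1,f_2)$ is equivalent to
\begin{equation}\label{weak}
\mu\,\fm(\phi,\chi)+\fa(\phi,\chi)=f_1(\chi)+\int_\Gamma f_2\,\tau\cdot\nabla^\perp\bar\chi\,ds\qquad\text{for all }\chi\in H^2_b .
\end{equation}

\begin{lemma}\label{l:stokes}
For $\Re\mu\ge0$, $\cV_\mu:H^3_b\to H^{-1}\times H^{1/2}$ is an isomorphism. If $\cV_\mu\phi=(f_1,f_2)$ then, uniformly in $\mu$ and $\xi$,
\begin{equation}\label{stokes}
\|\phi\|_3+\la\mu\ra\|\phi\|_1\ \simeq\ \|f_1\|_{-1}+|f_2|_{1/2}+\la\mu\ra^{1/4}|f_2|_0 .
\end{equation}
\end{lemma}

\begin{proof}
Korn's inequality gives $\fa(\phi,\phi)\gtrsim\|\phi\|_2^2$ on $H^2_b$, so \eqref{weak} has a unique solution in $H^2_b$. Taking $\chi=\phi$ and using $|f_\Gamma|_0^2\lesssim\|f\|_0\|f\|_1$, we find
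$$
\la\mu\ra^{1/2}\|\phi\|_1+\|\phi\|_2\lesssim\la\mu\ra^{-1/2}\|f_1\|_{-1}+\la\mu\ra^{-1/4}|f_2|_0 .
$$
This bounds $\la\mu\ra\|\phi\|_1$. By the Riesz theorem, $f_1(\chi)=\iint\tilde f\cdot\nabla^\perp\bar\chi$ with $\|\tilde f\|_0\lesssim\|f_1\|_{-1}$. Thus $v$ is a weak solution of the stationary Stokes system with force $\tilde f-\mu v\in L^2$, no slip at the wall, and traction $f_2\tau\in H^{1/2}$ at the surface. The classical $H^2$ estimate for this problem \cite{ADN,BF} bounds $\|\phi\|_3$. The reverse inequality follows from the trace inequality and interpolation.
\end{proof}

\section{High-frequency resolvent bound}\label{s:hf}

For $U=(\phi,\eta)$ and $f=(f_1,f_2,f_3)$ set
$$
\begin{aligned}
\|U\|_{(\lambda)}&=\|\phi\|_3+\la\lambda\ra\|\phi\|_1+|\eta|_{5/2}+\la\lambda\ra|\eta|_{3/2},\\
\|f\|_{(\lambda)}&=\|f_1\|_{-1}+|f_2|_{1/2}+\la\lambda\ra^{1/4}|f_2|_0+|f_3|_{3/2}.
\end{aligned}
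$$
The next bound takes over the role played by the damping estimates of \cite{RZ1}, and like them it requires no condition on the wave. Such bounds are classical near a state of rest \cite{Be,PS}. We give a direct proof, since the transport term $\bar u_1\eta_x$ is of principal order and is not small.

\begin{proposition}[Resolvent bound]\label{p:hf}
There is $\lambda_0$ such that, for $\Re\lambda\ge-1$, $|\lambda|\ge\lambda_0$ and all $\xi$, $T(\lambda,\xi)$ is invertible, and $U=T^{-1}f$ satisfies
$$
\|U\|_{(\lambda)}\lesssim\|f\|_{(\lambda)},\qquad \|\d U\|_{(\lambda)}\lesssim\|f\|_{(\lambda)}+\|\d f\|_{(\lambda)} .
$$
\end{proposition}

\begin{proof}
Let $TU=f$, $N=\|U\|_{(\lambda)}$ and $G=\|f\|_{(\lambda)}+|\lambda|^{-1/2}N$. For the first bound it suffices to show $N\lesssim G$, and we may assume $G\le N$. With $\mu=R(\lambda+1)$ and $b=\sigma(a\eta_x)_x$, the system reads
$$
\cV_\mu\phi=\big(\chi\mapsto(b_x,\chi_\Gamma),\,0\big)+(g_1,g_2),\qquad
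\lambda\eta+\bar u_1\eta_x+\d_x\phi_\Gamma=g_3,
$$
where $(\cdot,\cdot)$ is the $L^2$ pairing and $\|g\|_{(\lambda)}\lesssim G$ by interpolation. Put $\varphi=\phi-\cV_\mu^{-1}(g_1,g_2)$. Then
\begin{equation}\label{red}
\mu\,\fm(\varphi,\chi)+\fa(\varphi,\chi)=(b_x,\chi_\Gamma),\qquad
\lambda\eta+\bar u_1\eta_x+\d_x\varphi_\Gamma=\tilde g .
\end{equation}
Lemma~\ref{l:stokes} gives $|\tilde g|_{3/2}\lesssim G$ and $\|\varphi\|_3+|\lambda|\|\varphi\|_1\lesssim|\eta|_{5/2}\le N$. In particular $\|\varphi\|_2\lesssim G$.

We first show that inertia is of lower order. The second equation in \eqref{red} gives $|\lambda||\eta|_{1/2}\lesssim G$. The first, with $\chi=\varphi$, gives $|\lambda|\|\varphi\|_1^2\lesssim|\eta|_{1/2}\|\varphi\|_3$. Hence $|\lambda|\|\varphi\|_1\lesssim\sqrt{GN}$. Now test \eqref{red} with $-\d\chi$ and integrate by parts in $\fa$. This yields
\begin{equation}\label{diffd}
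\big|\fa(\d\varphi,\chi)-(b_{xx},\chi_\Gamma)\big|\lesssim\big(|\lambda|\|\varphi\|_1+\|\varphi\|_2\big)\|\chi\|_2\lesssim\sqrt{GN}\,\|\chi\|_2
\end{equation}
for smooth $\chi$, and by density for all $\chi\in H^2_b$. Letting $\chi$ range over $E(H^{3/2})$ bounds $|b_{xx}|_{-3/2}$, so
\begin{equation}\label{eta}
|\eta|_{5/2}\lesssim\|\d\varphi\|_2+\sqrt{GN}.
\end{equation}
Next take $\chi=\d\varphi$, for which $\chi_\Gamma=\tilde g-\lambda\eta-\bar u_1\eta_x$. Integration by parts gives
$$
(b_{xx},\eta)=\sigma\int a|\eta_{xx}|^2+O(|\eta|_{3/2}^2),\qquad \Re(b_{xx},\bar u_1\eta_x)=O(|\eta|_2^2).
$$
As $\Re\lambda\ge-1$, it follows that $\Re(b_{xx},\chi_\Gamma)\le C(GN+|\lambda||\eta|_{3/2}^2+|\eta|_2^2)\le C'GN$. By Korn's inequality, \eqref{diffd} and \eqref{eta}, we get $\|\d\varphi\|_2+|\eta|_{5/2}\lesssim\sqrt{GN}$. Lemma~\ref{l:stokes} and the equation for $\lambda\eta$ then give $N\lesssim\sqrt{GN}$, as claimed.

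This estimate used only the smoothness of the coefficients and $\bar h>0$. It therefore holds uniformly as we deform $\bar h$ to $1$, and $\bar u$ and the $c_j$ to $0$. At the end of the deformation the Fourier modes decouple. For real $\lambda\geq\lambda_0$, Lemma~\ref{l:stokes} reduces each mode to a scalar equation, which is solvable because it is injective. So the range is dense as well as closed, and by the method of continuity $T(\lambda,\xi)$ is onto. Since $T_1$ is compact, $T$ has index zero for every $\lambda$, and invertibility follows from the a priori estimate. The bound on $\d U$ follows by difference quotients, as the commutator of $\d$ with $T$ is bounded in the norms $\|\cdot\|_{(\lambda)}$.
\end{proof}

By analytic Fredholm theory, $T(\cdot,\xi)$ is invertible outside a discrete set $\operatorname{Sp}(\xi)$ of {\it Floquet eigenvalues}. We recall the following from \cite[Chapters IV and XI]{GGK}. For a circle avoiding $\operatorname{Sp}(\xi)$, put $Q=\frac1{2\pi i}\oint T^{-1}d\lambda$. Then $QT_1$ is a projection onto the range of $Q$, and its rank is the total algebraic multiplicity of the enclosed eigenvalues. There is an operator $A$ on this range such that
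\begin{equation}\label{pencil}
Tq=T_1(\lambda-A)q\ \text{ on the range},\qquad T^{-1}-(\lambda-A)^{-1}Q\ \text{ is holomorphic in the disc}.
\end{equation}
Algebraic multiplicity is unchanged on taking Schur complements, and for a matrix function it is the order of vanishing of the determinant.

\section{From spectral to nonlinear stability}\label{s:stab}

As in \cite{JNRZ1,RZ1}, we call a roll wave {\it diffusively spectrally stable} if the following hold.
\begin{enumerate}
\item[\bf(D1)] $\operatorname{Sp}(\xi)\subset\{\Re\lambda<0\}\cup\{0\}$ for $|\xi|\le\pi/\Xi$.
\item[\bf(D2)] For some $\theta>0$, $\operatorname{Sp}(\xi)\subset\{\Re\lambda\le-\theta\xi^2\}$ for $|\xi|\le\pi/\Xi$.
\item[\bf(D3)] The eigenvalue $0\in\operatorname{Sp}(0)$ has algebraic multiplicity two.
\item[\bf(H)] The two eigenvalues issuing from it have distinct $\xi$-derivatives at $\xi=0$.
\end{enumerate}
We assume these throughout this section.

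We now work on the whole line. For a time interval $I$, let $\EE(I)$ and $\FF(I)$ be the spaces defined respectively by
$$
\begin{aligned}
U,\ \d U&\in(L^2_tH^3_b\cap H^1_tH^1)\times(L^2_tH^{5/2}\cap H^1_tH^{3/2}),\\
f,\ \d f&\in L^2_tH^{-1}\times(L^2_tH^{1/2}\cap H^{1/4}_tL^2)\times L^2_tH^{3/2}.
\end{aligned}
$$
Elements of $\EE(I)$ are continuous in time with values in $\II=\{(\phi,\eta):\ \phi,\d\phi\in H^2_b,\ \eta\in H^3\}$. Let $\vartheta_j=\vartheta(\cdot-j\Xi)$, $\vartheta\in C_c^\infty$, be a partition of unity. We measure localization by
$$
\|f\|_{\ell^1Y}=\sum_j\|\vartheta_jf\|_Y ,
$$
which is bounded, for instance, by a multiple of $\|\la x\ra f\|_Y$. For a pair $W=(U,\psi)$, with $\psi(x,t)$ a phase, set
$$
\|W\|_{[n]}=\|U\|_{\EE(n,n+1)}+\|(\psi_x,\psi_t)\|_{H^6(\R\times(n,n+1))},\qquad n=0,1,2,\dots
$$

\subsection{Linear estimate}
The separation of the phase and the rescaling of the Jordan block in the next proof follow \cite{JZ,JZN,JNRZ1}.

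\begin{proposition}\label{p:lin}
There is a linear map $f\mapsto W=(U,\psi)$, defined on forcings supported in $0\le t\le1$, such that $\cL(U-\psi\bar U')=f$ for $t>0$, $U(0)=0$, $\psi$ is smooth and vanishes for $t\le1$, and
$$
\|W\|_{[n]}\lesssim(1+n)^{-1/4}\|f\|_{\ell^1\FF(0,1)} .
$$
If $f_3=0$, the same bound holds with $(1+n)^{-3/4}$.
\end{proposition}

\begin{proof}
Use \eqref{pencil} with a small circle about $0$ and $|\xi|\le\xi_0\ll1$. Averaging the third equation gives
\begin{equation}\label{mass}
\big[(T(\lambda,\xi)U)_3\big]=\lambda[\eta]+i\xi\,[\phi_\Gamma+\bar u_1\eta].
\end{equation}
In particular the height component of $Q(0)f$ has mean $[f_3]$. By (D3) we may thus choose an analytic basis $q_1(\xi),q_2(\xi)$ of the range of $Q(\xi)$, with $q_1(0)=\bar U'$ and with $q_2(0)$ of mean height $1$. Since $T^{-1}$ preserves one tangential derivative, the $\d q_j$ are also analytic with values in $H^3_b\times H^{5/2}$. In this basis the second coordinate of $Q(\xi)f$ is $[f_3]+O(|\xi|\|f\|_{(0)})$.

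The first column of $A(0)$ vanishes. By \eqref{pencil} and \eqref{mass}, the mean height of $Aq_j$ is $-i\xi$ times the mean flux of $q_j$. This is $O(\xi)$ for $j=2$ and, by \eqref{noflux}, $O(\xi^2)$ for $j=1$. Hence $A_{11},A_{22}=O(\xi)$ and $A_{21}=O(\xi^2)$. With $\Theta=\operatorname{diag}(i\xi,1)$ we obtain
$$
\Theta A\Theta^{-1}=i\xi B(\xi),\qquad A\Theta^{-1}=O(1),
$$
with $B$ analytic. By (H), $B(\xi)$ is boundedly diagonalizable, so (D2) gives $|e^{i\xi B t}|\lesssim e^{-\theta\xi^2t}$.

Let $\check f(\xi)$ be the Bloch transform of $f$. Its norm in $\FF$ over one period is at most $C\|f\|_{\ell^1\FF(0,1)}$, uniformly in $\xi$. Here we use that extension by zero is bounded on $H^{1/4}$. Normalize this bound to be $1$. By (D1)--(D3), compactness and Proposition~\ref{p:hf}, there is $\theta'>0$ such that
$$
T^{-1}-1_{|\xi|\le\xi_0}(\lambda-A)^{-1}Q
$$
is holomorphic and obeys the bounds of Proposition~\ref{p:hf} on all of $\Re\lambda\ge-\theta'$. By the Paley--Wiener and Plancherel theorems in time, the solution of $\cL\tilde U=f$ with zero data has Bloch transform
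$$
1_{|\xi|\le\xi_0}(b_1q_1+b_2q_2)+r,\qquad b(t)=\int_0^te^{(t-s)A}Q\check f(s)\,ds,\qquad\|e^{\theta't}r\|_{\EE(\R_+)}\lesssim1 .
$$
The vector $b$ is bounded in $H^1(0,2)$. For $t\ge1$ and each $k\ge1$,
\begin{equation}\label{b}
|\xi b_1|+|b_2|+|\d_t^kb|\lesssim e^{-\theta\xi^2t}\int_0^1|\Theta Q\check f(s)|\,ds .
\end{equation}
The last integral is $O(1)$ in general and $O(|\xi|)$ if $f_3=0$.

Let $\psi$ have Fourier transform $-1_{|\xi|\le\xi_0}b_1$, multiplied by a smooth function of $t$ equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Put $U=\tilde U+\psi\bar U'$. For $t\ge2$ its Bloch transform is
$$
1_{|\xi|\le\xi_0}\big(b_1(q_1(\xi)-q_1(0))+b_2q_2\big)+r .
$$
The bounds now follow from \eqref{b} and Parseval's identity, since the norm of $|\xi|^je^{-\theta\xi^2n}$ in $L^2(-\xi_0,\xi_0)$ is $O((1+n)^{-1/4-j/2})$. For real $f$ we take real parts.
\end{proof}

\subsection{Nonlinear estimate}
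To use the better rate in Proposition~\ref{p:lin}, we need unknowns for which the mass equation has no nonlinear term. For St.~Venant, Lagrangian coordinates serve a similar purpose \cite{JZN}. Here we associate with $W=(\phi,\eta,\psi)$ the flow $(\Psi,h)$ given by
\begin{equation}\label{ansatz}
\begin{gathered}
w=\frac{E\eta}{1+\psi_x},\qquad \Phi(x,y,t)=(x+\psi,\ y+w),\\
h(x+\psi,t)=\bar h+\frac{\eta}{1+\psi_x},\qquad
\Psi\circ\Phi=\bar\Psi+\phi+\bar\Psi_y\,E\eta+\psi_t\,w .
\end{gathered}
\end{equation}
For small $W$, the map $\Phi(\cdot,t)$ is a diffeomorphism from the domain of the wave onto that of the flow, and the conditions at the wall hold. For a given $\psi$, every flow near the modulated wave is of this form for exactly one $U$. We pull back the residuals \eqref{res} by setting
$$
\mathcal G(W)=\Big(\chi\mapsto\cF_1(\chi\circ\Phi^{-1}),\ \ \cF_2(x+\psi,t),\ \ (1+\psi_x)\,\cF_3(x+\psi,t)\Big).
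$$

\begin{proposition}\label{p:nl}
One has $\mathcal G(W)=\cL(U-\psi\bar U')-\cN(W)$, where $\cN(0)=0$, $\cN_3\equiv0$ and, for $\|W\|_{[n]}$ and $\|W'\|_{[n]}$ small,
$$
\|\cN(W)-\cN(W')\|_{\ell^1\FF(n,n+1)}\lesssim\big(\|W\|_{[n]}+\|W'\|_{[n]}\big)\|W-W'\|_{[n]} .
$$
\end{proposition}

\begin{proof}
Let $\tilde h$ and $\tilde q$ be $h$ and $\Psi_\Gamma$ evaluated at $x+\psi$. By the chain rule and \eqref{ansatz},
$$
\mathcal G_3=\d_t\big((1+\psi_x)\tilde h\big)+\d_x(\tilde q-\psi_t\tilde h)
=\d_t(\eta+\bar h\psi_x)+\d_x(\phi_\Gamma+\bar u_1\eta-\bar h\psi_t).
$$
By \eqref{noflux} this equals $(\cL(U-\psi\bar U'))_3$. So $\cN_3=0$.

Next, $\vartheta_j\mathcal G$ depends only on the restriction of $(U,\psi_x,\psi_t)$ to a box of fixed size around the support of $\vartheta_j$, and in the same way for all $j$ and $n$. We claim that it is an analytic function of this restriction near $0$. On such a box in $(x,z,t)$, let $\bA$, $\bB$ and $\bL$ consist of the $f$ for which $f$ and $\d f$ lie, respectively, in
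$$
L^2_tH^2\cap H^1_tL^2,\qquad L^2_tH^1\cap H^{1/2}_tL^2,\qquad L^2_tL^2 .
$$
For $f\in\bA$ the functions $f$ and $\d f$ lie in $L^\infty_tH^1$. Thus $f\in L^\infty$, $\d f\in L^\infty_tL^2_xL^\infty_z$, and $\nabla f,\d\nabla f\in L^4$ by Ladyzhenskaya's inequality. Also $\bL\subset L^2_tL^\infty_xL^2_z$. Leibniz' rule gives
$$
\bA\cdot\bL\subset\bL,\qquad\nabla\bA\cdot\nabla\bA\subset\bL,\qquad\bA\cdot\bA\subset\bA .
$$
Extension by reflection and the Fourier transform show that $\nabla\bA\subset\bB=[\bL,\bA]_{1/2}$, whence $\bA\cdot\bB\subset\bB$. They also show that the trace of an element of $\bB$ lies, with its $x$-derivative, in $L^2_tH^{1/2}\cap H^{1/4}_tL^2$.

Now $\nabla\Phi$ and $\nabla(\Psi\circ\Phi)$ are analytic with values in the algebra $\bA$. Hence so are $(\nabla\Phi)^{-1}$, $u\circ\Phi$, and extensions of $n$ and $\tau$ built from $\d\Phi$. It follows that $(\Delta u)\circ\Phi$ and $(u\cdot\nabla u)\circ\Phi$ are analytic with values in $\bL$. So is
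$$
u_t\circ\Phi=(u\circ\Phi)_t-\Phi_t\cdot(\nabla u)\circ\Phi,
$$
because $\Phi_t\in L^2_tL^\infty$ and $(\nabla u)\circ\Phi\in L^\infty_tL^2$, together with their $\d$-derivatives. The surface stresses and the curvature are traces of elements of $\bA\cdot\nabla\bA\subset\bB$. Finally, a force $F$ contributes $\iint(\nabla\Phi)^T(F\circ\Phi)\cdot\nabla^\perp\chi$ to $\mathcal G_1$, and the surface integral in $\cF_1$ is invariant under reparametrization. This proves the claim.

It suffices to compute the differential at $0$ on smooth $W$. Along the flows associated with $sW$, the derivative of $(\Psi,h)$ at $s=0$, at a fixed point of space, is $U-\psi\bar U'$. The residuals vanish at $s=0$, so the pullback has no effect at first order, and the differential is $\cL(U-\psi\bar U')$. Taylor's formula now gives the stated bound for each $\vartheta_j\cN$, with local norms on the right. We sum over $j$ by the Cauchy--Schwarz inequality.
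\end{proof}

\subsection{Asymptotic stability}
We describe initial data by $U_0=(\phi_0,\eta_0)$, through \eqref{ansatz} with $\psi\equiv0$. In particular $h|_{t=0}=\bar h+\eta_0$.

\begin{theorem}[Nonlinear stability]\label{t:nonlinear}
Let $R>0$, $\sigma>0$, $\gamma\ge0$, and let $(\bar u,\bar h)$ be a roll wave of \eqref{ns} satisfying {\rm(D1)--(D3)} and {\rm(H)}. There are $\epsilon_0,C>0$ such that, if $\epsilon=\|U_0\|_{\ell^1\II}\le\epsilon_0$, then \eqref{ns} has a global solution with these data. It has the form \eqref{ansatz}, with $\psi=0$ for $t\le1$ and $\|W\|_{[n]}\le C\epsilon(1+n)^{-1/4}$. In particular, in the frame of the wave and for all $t\ge0$,
$$
\|h(\cdot+\psi(\cdot,t),t)-\bar h\|_{H^3(\R)}+\|u\circ\Phi(\cdot,t)-\bar u\|_{H^1\cap L^\infty}+\|(\psi_x,\psi_t)(\cdot,t)\|_{H^5(\R)}\le C\epsilon\,(1+t)^{-1/4}.
$$
The solution is unique among those for which $U$, defined with this $\psi$, is locally in time in $\EE$.
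\end{theorem}

\begin{proof}
We first extend the data in time. Extend $\phi_0$ by zero to $z<0$ and by reflection across $z=1$. Convolve it at scale $\sqrt t$ with a $C_c^\infty$ kernel supported in $z>0$, of integral one and with vanishing first moments. Mollify $\eta_0$ at scale $t$, and multiply both by a cutoff in $t$. By Plancherel's theorem this yields $U^0$, supported in $t\le1$, with $U^0(0)=U_0$. The construction is local in $x$, so $\|U^0\|_{\ell^1\EE(0,1)}\lesssim\epsilon$.

Let $\mathcal K_m$ be the map of Proposition~\ref{p:lin}, translated so as to act on the restriction of a forcing to $(m,m+1)$, with output zero for $t\le m$. Any solution of
$$
W=(U^0,0)-\mathcal K_0\,\cL U^0+\sum_{m\ge0}\mathcal K_m\,\cN(W)
$$
has the right data and satisfies $\mathcal G(W)=0$. Put $\|W\|=\sup_n(1+n)^{1/4}\|W\|_{[n]}$. Since $\cN_3=0$, Propositions \ref{p:lin} and \ref{p:nl} bound the $[n]$-norm of the sum by
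$$
C\|W\|^2\sum_{m=0}^n(1+n-m)^{-3/4}(1+m)^{-1/2}\lesssim\|W\|^2(1+n)^{-1/4},
$$
and likewise for differences. The right-hand side is therefore a contraction of the ball $\|W\|\le C\epsilon$. The bounds at fixed time follow from $\EE\subset C_t\II$ and $\bA\subset C_t(H^1\cap L^\infty)$.

For uniqueness, suppose that a second solution $U+Z$ agrees with $U$ up to time $t_0$. Let $\tilde Z$ be obtained from $Z|_{(t_0,t_0+s)}$ by even reflection about $t_0+s$ and extension by zero. Its norm is at most $2\|Z\|_{\EE(t_0,t_0+s)}$, which tends to $0$ with $s$. On $(t_0,t_0+s)$ we have $\cL Z=\cN(U+\tilde Z,\psi)-\cN(U,\psi)$. Solutions of the linear problem are unique and causal, by the Laplace transform and Proposition~\ref{p:hf}. So Propositions \ref{p:lin} and \ref{p:nl} give $\|Z\|\lesssim(\epsilon+\|Z\|)\|Z\|$ in $\EE(t_0,t_0+s)$, and $Z=0$ there for small $s$.
\end{proof}

\section{The vertical film case}\label{s:vertical}

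\subsection{Scaling, and the waves of KdV-KS}
From now on $\gamma=0$. We define $\delta,\eps>0$ by
\begin{equation}\label{scale}
R=\tfrac{15}4\,\delta\eps,\qquad\sigma=6\,\delta/\eps,\qquad\text{and assume}\qquad 0<\delta\ll1,\quad 0<\eps\le\delta^{9/2}.
\end{equation}
All constants below are independent of $\delta$ and $\eps$. We use the variables
\begin{equation}\label{slow}
X=\eps x,\quad h=1+\tfrac12\eps^2H(X),\quad c=2+2\eps^2C,\quad\lambda=2\eps^3\Lambda,\quad\xi=\eps\zeta,
\end{equation}
and functions of period $P$ in $X$. We write $\dz=\d_X+i\zeta$, $D=-i\d_X$, and $\omega\in(2\pi/P)\mathbb Z$ for the Fourier variable. Formally \cite{TK}, this scaling leads to the KdV-KS equation
$$
H_t+HH_X+H_{XXX}+\delta(H_{XX}+H_{XXXX})=0 .
$$
Its traveling waves, and the Bloch symbols of the linearization about them, are given by
\begin{equation}\label{kdvks}
\big(\tfrac12H_\delta^2-C_\delta H_\delta+H_\delta''+\delta(H_\delta'+H_\delta''')\big)'=0,\qquad
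L^\delta_\zeta=-\dz\big(H_\delta-C_\delta+\dz^2+\delta(\dz+\dz^3)\big).
\end{equation}
We use the following known facts, which are collected in this form in \cite[\S1.1.3]{BJNRZ}. The mean is normalized by Galilean invariance.

\begin{proposition}[\cite{EMR,BD,B}]\label{p:kdv}
Let $8.45<P<26.05$.
\begin{enumerate}
\item[(K1)] For $0\le\delta\ll1$ there are $P$-periodic solutions $(H_\delta,C_\delta)$ of \eqref{kdvks} with $[H_\delta]=0$. Here $H_0$ is a cnoidal wave, and $(H_\delta,C_\delta)$ has a first-order expansion at $\delta=0$ with remainder $O(\delta^2)$ in each $C^k$.
\item[(K2)] For real $|\zeta|\le\pi/P$, the spectrum of $L^0_\zeta$ is purely imaginary and its nonzero eigenvalues are simple. Zero is an eigenvalue only for $\zeta=0$. It has algebraic multiplicity three and splits as $\Lambda_j(\zeta)=i\zeta\alpha_j(\zeta)$, $j=1,2,3$, with the $\alpha_j(0)$ real and distinct.
\item[(K3)] Let $\Lambda^0+\delta\Lambda^1+O(\delta^2)$ be the eigenvalue of $L^\delta_\zeta$ issuing from a nonzero eigenvalue $\Lambda^0$ of $L^0_\zeta$. The supremum of $\Re\Lambda^1$ over all such $(\zeta,\Lambda^0)$ is negative.
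\end{enumerate}
\end{proposition}

The simplicity in (K2) and the sign in (K3) were proved by Barker \cite{B} using interval arithmetic. We fix such a period $P$.

\subsection{Elimination of the velocity}
Let $H^{r,s}$ have the norm $\|\phi\|_{r,s}=\|\la D\ra^r\phi\|_s$, where $\|\cdot\|_s$ involves derivatives in $(x,z)$ but is computed with the measure $dX\,dz$. On the surface this means $|\eta|_{r,s}=\|\la D\ra^r\la\eps D\ra^s\eta\|_{L^2(0,P)}$. Let $Z^r$ be the surface space $H^{r,-1/2}$, and note that $|\eta|_{r,5/2}\le\|\eta\|_{Z^{r+3}}$.

The multiplier $J=\la\eps D\ra^{1/2}$ is an isometry from the usual periodic space $H^r$, in the variable $X$, onto $Z^r$. The symbols of $J^{\pm1}-1$ are $O(\eps|\omega|)$, so
\begin{equation}\label{J}
J^{-1}L^\delta_\zeta J=L^\delta_\zeta+O(\eps):\ H^{r+3}\to H^{r-1}.
\end{equation}

On the flat strip Lemma~\ref{l:stokes} holds for each mode $e^{ikx}$, uniformly in $k\in\R$, and so uniformly in the period. Let $K_0(k,\mu)$ be the symbol of the map $F\mapsto\phi_\Gamma$, where $\cV_\mu\phi=(\chi\mapsto(F,\chi_\Gamma),0)$. For $\Re\mu\ge0$, and by perturbation for small $|\mu|$,
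\begin{equation}\label{K0}
|K_0(k,\mu)|\lesssim\la k\ra^{-3},\qquad|K_0(k,\mu)-K_0(k,0)|\lesssim|\mu|\la k\ra^{-5}.
\end{equation}
The second bound uses the resolvent identity and $\|\phi\|_1\lesssim\la k\ra^{-2}\|\phi\|_3$. On one mode,
\begin{equation}\label{aflat}
\fa(\phi,\chi)=\int_0^14k^2\phi'\bar\chi'+(\phi''+k^2\phi)(\bar\chi''+k^2\bar\chi)\,dz ,
\end{equation}
and $K_0(k,0)=\sup_\chi|\chi(1)|^2/\fa(\chi,\chi)\simeq\la k\ra^{-3}$ by the Korn and trace inequalities. At $k=\mu=0$ the solution for $F=1$ is $\chi_0=z^2/2-z^3/6$, so $K_0(0,0)=1/3$. We set
$$
M=3K_0(\eps D,0).
$$
Then $M:Z^r\to H^{r,5/2}$ is an isomorphism with uniform bounds, and $M^{-1}-1$ has symbol $O(\eps|\omega|\la\eps\omega\ra^2)$.

\smallskip
{\it Frozen flows.} Given $(H,C)$, we solve the steady equations $\cF_1=\cF_2=0$ without imposing $\cF_3=0$. Fix an integer $r\ge1$. With $\eta=h-1$, use the chart $y=z+E\eta$ and write $\Psi=z^2-z^3/3-cz+\phi$. Regard $F=\sigma\kappa_x$ for the moment as an independent datum.

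The space $H^r_XH^1_z$ multiplies $H^r_XL^2_z$. Hence, uniformly in $\eps$, $H^{r,1}$ and $H^{r,2}$ are algebras which multiply $H^{r,0}$. As in Proposition~\ref{p:nl}, $(\cF_1,\cF_2)\in H^{r,-1}\times H^{r,1/2}$ is then a uniformly bounded analytic function of $(\phi,\eta,F,c-2)$ in a fixed ball of $H^{r,3}_b\times H^{r,5/2}\times Z^r\times\C$. It vanishes for $\phi=\eta=F=0$, where its $\phi$-derivative is $\cV_0+O(R)$. The implicit function theorem gives $\phi$, and thus the flux $\Psi_\Gamma\in H^{r,5/2}$, as bounded analytic functions of $(\eta,F,c-2)$ on a fixed ball. Now substitute
$$
\eta=\tfrac12\eps^2H,\qquad F=3\delta\eps^4\big(H'(1+\tfrac14\eps^6H'^2)^{-1/2}\big)'',\qquad c=2+2\eps^2C,
$$
noting that $Z^{r+2}$ is an algebra uniformly in $\eps$. We call the result the {\it frozen flow} of $(H,C)$, and define
$$
\fq(H,C)=\eps^{-4}M^{-1}\big(\Psi_\Gamma-(\tfrac23-c)\big),\qquad \fq(0,C)=0 .
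$$
The frozen flow is a traveling wave exactly when $\d_X\fq=0$. Each of the first two derivatives in $(H,C)$ produces a factor $\eps^2$. Moreover $\Psi_\Gamma-(\frac23-c)$ and its $c$-derivatives are $O(\eps^2)$. Therefore, on bounded sets of $Z^{r+3}\times\R$ and with values in $Z^r$,
\begin{equation}\label{q2}
d^2\fq=O(1),\qquad\d_C^2\fq=O(\eps^2).
\end{equation}

Suppose now that $H$ is bounded with sufficiently many derivatives. Then
\begin{equation}\label{lub}
\Psi=hy^2-\tfrac13y^3-cy+O(\eps^3),
\end{equation}
together with any prescribed number of derivatives in $(X,y)$. Indeed, every term in the residual of the explicit expression contains an $x$-derivative of $h$, and is $O(\eps^3)$. So the error is $O(\eps^3)$ in $H^{r,3}$, with $r$ as large as we wish. The vorticity equation $\Delta^2\Psi=Ru\cdot\nabla\Delta\Psi$, solved for the fourth $z$-derivative of the error, then gives the higher $z$-derivatives inductively.

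\smallskip
{\it The linearized flux.} Linearize about a frozen flow, as in \eqref{lin}. Let $V(\lambda)\phi$ be the first two components of $T(\lambda,\xi)(\phi,0)$. When $V(\lambda)$ is invertible, the first two homogeneous equations determine $\phi$ from $\eta$, and we set
$$
\cQ(\lambda)\eta=\phi_\Gamma+\bar u_1\eta=\sigma\eps^3K(\lambda)\,\dz^2(a\,\dz\eta)+G(\lambda)\eta .
$$
Here $K(\lambda)$ is defined like $K_0$, with $V(\lambda)$ in place of $\cV_\mu$. The operator $G(\lambda)$ collects the terms coming from $\bar u_1\eta$, $c_1$, $c_2$ and $c_3$.

\begin{lemma}[Long-wave limit]\label{l:lw}
For each integer $r\ge0$ there is $N(r)$ such that the following holds for $H$ bounded in $C^{N(r)}$, $C$ bounded, $\zeta$ bounded in $\C$, and $\delta$ small. If $\Re\lambda\ge0$ or $|\lambda|\le1$, then $V(\lambda)$ is invertible, and
\begin{align}
K(\lambda)&=K_0(\eps D,R\lambda)+O(\eps)&&:\ Z^r\to H^{r,5/2},\label{lwK}\\
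G(\lambda)&=G(0)+O(R|\lambda|)&&:\ H^{r,3/2}\to H^{r,5/2},\label{lwG}\\
\tfrac12\eps^{-2}M^{-1}G(0)&=H-C+\dz^2+\delta\dz+O(\eps)&&:\ Z^{r+3}\to Z^r.\label{lwG0}
\end{align}
Consequently
\begin{equation}\label{lwQ}
\tfrac12\eps^{-2}M^{-1}\cQ(\lambda)=H-C+\dz^2+\delta(\dz+\dz^3)+O(\eps+\eps^2|\Lambda|):\ Z^{r+3}\to Z^r .
\end{equation}
\end{lemma}

\begin{proof}
We use the coordinate $z=y/h$. Since $R$, $\xi$ and $h-1$ are $O(\eps)$, the operator $V(\lambda)$ differs from the flat operator $\cV_{R\lambda}$ by $O(\eps)$ in the norms of \eqref{stokes}, weighted by $\la D\ra^r$. A Neumann series gives invertibility and \eqref{lwK}. As $V(\lambda)-V(0)=(R\lambda\,\fm,0)$, the resolvent identity gives \eqref{lwG}. Next, $\sigma\eps^3/(2\eps^2)=3\delta$ and $a=1+O(\eps^6)$, so \eqref{lwQ} follows from \eqref{K0} and \eqref{lwK}--\eqref{lwG0}. It remains to prove \eqref{lwG0}, and we now take $\lambda=0$.

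Consider first $H=0$, marked by a subscript $\flat$. Then $\bar u_1=2z-z^2-c$, $c_1=c_3=0$ and $c_2=-2$. Thus $G_\flat$ has symbol $1-c+g(k)$, $k=\eps(\omega+\zeta)$, where $g(k)=\phi(1)$ and $V_\flat\phi=(0,2)$. The function $g$ is bounded, and it is analytic in $(k,R,c)$ near $(0,0,2)$. At $k=0$ the solution is $\phi_0=z^2$. To first order, a perturbation of the weak form changes $\phi(1)$ by minus its value at $(\phi_0,\chi_0)$. The perturbations coming from \eqref{aflat} and from convection are, at $c=2$,
$$
k^2\int_0^1(4\phi_0'\chi_0'+\phi_0''\chi_0+\phi_0\chi_0'')\,dz=2k^2,\qquad
iRk\int_0^1(\bar u_1\phi_0'-\bar u_1'\phi_0)\chi_0'\,dz=-\tfrac8{15}iRk .
$$
Hence $g(k)=1-2k^2+\frac8{15}iRk+O(|k|^3+R|k|^2+R\eps^2|k|)$. By \eqref{scale}, for $|\eps\omega|\le1$ the symbol of $\frac12\eps^{-2}M^{-1}G_\flat$ is
$$
-C-(\omega+\zeta)^2+i\delta(\omega+\zeta)+O(\eps\la\omega\ra^3).
$$
The same formula holds for $|\eps\omega|\ge1$, where all terms on both sides are $O(\eps|\omega|^3)$. This is \eqref{lwG0} for $H=0$.

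For general $H$, \eqref{lub} and $\bar p_y=\Delta\bar u_2-R\bar u\cdot\nabla\bar u_2$ show that $c_1$, $c_2+2$, $c_3$ and $(\bar u_1)_\Gamma-(h^2-c)$ are $O(\eps^3)$. Also $h_x$, $\bar u_2$ and $\bar u_x$ are $O(\eps^3)$. Inspection of \eqref{lin} then gives $V=V^\circ+V'+O(\eps^3)$, where
$$
V^\circ\phi=\Big(\chi\mapsto-\iint h^{-3}\phi_{zzz}\chi_z\,dz\,dX,\quad h^{-2}\phi_{zz}|_{z=1}\Big),
$$
and every term of $V'$ contains a derivative $\eps\dz$ acting on $\phi$. The coefficients of $V'$ differ from those of $V'_\flat$ by $O(\eps^2)$.

Let $V_\flat\phi_\flat=(0,2\eta)$ with $\|\eta\|_{Z^{r+3}}\le1$. Then $\|\phi_\flat\|_{r+1,3}\lesssim1$, so $V'_\flat\phi_\flat=O(\eps)$. By the equation, the first component of $V^\circ_\flat\phi_\flat$ is $O(\eps)$ as well. Now $V^\circ(h^2\phi_\flat)$ is obtained from $V^\circ_\flat\phi_\flat$ by multiplying that component by $h^{-1}=1+O(\eps^2)$, and $V'(h^2\phi_\flat)=V'_\flat\phi_\flat+O(\eps^3)$. Hence $V(h^2\phi_\flat)=(0,2\eta)+O(\eps^3)$. It follows that, in $H^{r,5/2}$,
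$$
G(0)\eta=(h^2-c)\eta+h^2g\eta+O(\eps^3)=G_\flat\eta+(h^2-1)(1+g)\eta+O(\eps^3).
$$
Since $|g-1|\lesssim\eps\la\omega\ra/\la\eps\omega\ra$, this equals $G_\flat\eta+2\eps^2H\eta+O(\eps^3)$. Finally $M^{-1}(H\eta)=H\eta+O(\eps)$ in $Z^r$.
\end{proof}

\subsection{Robustness of the KdV-KS spectrum}
We need a form of the stability theorem of \cite{JNRZ2} that tolerates nonlocal perturbations whose size is a power of $\delta$. The two mechanisms below, an energy estimate at high frequency and an interlacing of characteristic speeds at the origin, were identified in that paper. In this subsection $\|\cdot\|_s$ is the usual periodic Sobolev norm in $X$.

\begin{lemma}\label{l:mid}
There is $\Lambda_*$, independent of $\delta$, such that $\delta\|v\|_3\lesssim\|(\Lambda-L^\delta_\zeta)v\|_{-1}$ for $\Re\Lambda\ge0$, $|\Lambda|\ge\Lambda_*$ and real $|\zeta|\le\pi/P$.
\end{lemma}

\begin{proof}
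Let $f=(\Lambda-L^\delta_\zeta)v$ and $\mathcal H=-\dz^2-H_\delta+C_\delta$, so that $L^\delta_\zeta=\dz\mathcal H-\delta(\dz^2+\dz^4)$. Pairing with $\mathcal Hv$ gives
$$
\Re\Lambda\,(v,\mathcal Hv)+c_0\delta\|v\|_3^2\le c_0^{-1}\big(\delta\|v\|_0^2+\|f\|_{-1}\|v\|_3\big)
$$
for some $c_0>0$. The equation itself gives $|\Lambda|\|v\|_{-3}\lesssim\|v\|_1+\|f\|_{-1}$. If $\|v\|_1\ge\|f\|_{-1}$, interpolation yields $\|v\|_0\lesssim|\Lambda|^{-1/4}\|v\|_1$. Then $(v,\mathcal Hv)\ge0$, and the term $\delta\|v\|_0^2$ is absorbed. Otherwise $|\Lambda|\|v\|_0^2\lesssim\|f\|_{-1}\|v\|_3$, which controls both $\delta\|v\|_0^2$ and the negative part of $\Re\Lambda\,(v,\mathcal Hv)$. In either case $\delta\|v\|_3^2\lesssim\|f\|_{-1}\|v\|_3$.
\end{proof}

Let $\mathcal O=\{|\Lambda|<2\Lambda_*,\ |\zeta|<2\pi/P\}\subset\C^2$. Call a holomorphic family $S(\Lambda,\zeta):H^3\to H^{-1}$ on $\mathcal O$ {\it admissible} if:
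\begin{enumerate}
\item[(i)] $S=\Lambda-L^\delta_\zeta+O(\delta^{7/2})$;
\item[(ii)] $\overline{S(\Lambda,\zeta)v}=S(\bar\Lambda,-\bar\zeta)\bar v$;
\item[(iii)] $S=\Lambda\mathcal M+\dz\,\mathcal A(\Lambda,\zeta)$, with $\mathcal M$ a fixed Fourier multiplier and $\mathcal A$ holomorphic, and $\mathcal A(0,0)e=0$ for some $e\ne0$ of mean zero.
\end{enumerate}
The family $\Lambda-L^\delta_\zeta$ itself is admissible, with $e=H_\delta'$.

Let $\Pi$ project onto the modes $|\omega|\le\omega_*$, with $\omega_*$ large and fixed, and let $\Pi'=1-\Pi$. On the remaining modes the symbol of $\dz^3+\delta(\dz^2+\dz^4)$ has modulus $\gtrsim|\omega|^3+\delta\omega^4$, while the rest of $\Lambda-L^\delta_\zeta$ has order one. By a Neumann series and a bootstrap, $B_\delta=\Pi'(\Lambda-L^\delta_\zeta)\Pi'$ is invertible on the range of $\Pi'$, and for each $s\ge-1$
\begin{equation}\label{high}
\|B_\delta^{-1}\|_{H^s\to H^{s+3}}+\delta\|B_\delta^{-1}\|_{H^s\to H^{s+4}}\lesssim1 .
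\end{equation}
For admissible $S$, the block $B=\Pi'S\Pi'$ therefore has inverse $B_\delta^{-1}+O(\delta^{3/2})$ from $H^{-1}$ to $H^3$. Define
$$
\cR=\Pi-\Pi SB^{-1}\Pi',\qquad\Sigma=\cR S\Pi,\qquad\cD(\Lambda,\zeta)=\det\Sigma .
$$
Thus $\Sigma$ is the Schur complement of $B$, and $\cR S=\Sigma\Pi$. The zeros of $\cD(\cdot,\zeta)$ are the eigenvalues of $S(\cdot,\zeta)$, with multiplicity. By (K1), \eqref{high} and the resolvent identity, $B_\delta^{-1}$ has a first-order expansion in $\delta$ when applied to smooth functions. Hence, uniformly on $\mathcal O$,
\begin{equation}\label{D}
\cD=\cD_0+\delta\cD_1+O(\delta^{3/2}),
\end{equation}
where $\cD_0$ and $\cD_1$ {\it are the same for all admissible families}. The zeros of $\cD_0$ are the eigenvalues of $L^0_\zeta$, and at a simple one $\Lambda^1=-\cD_1/\d_\Lambda\cD_0$.

Moreover $\cD$ vanishes to second order at the origin. To see this, put $\ell=|\Lambda|+|\zeta|$. By (iii), $Se=O(\ell)$, $[Sv]=O(\ell)\|v\|_3$ and $[Se]=O(\ell^2)$. Also $\Pi e\neq0$, since $B$ is invertible. So, in suitable bases, the column $\Sigma\Pi e=\cR Se$ and the row of means are $O(\ell)$, and their common entry is $O(\ell^2)$.

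\begin{lemma}\label{l:low}
Let $S$ be admissible and $\delta$ small. Then $\cD$ has no zero with $\Re\Lambda\ge0$, $|\Lambda|\le\Lambda_*$ and real $|\zeta|\le\pi/P$, other than $(0,0)$. The zero $\Lambda=0$ of $\cD(\cdot,0)$ is exactly double, with $|\d_\Lambda^2\cD(0,0)|\simeq\delta$. It splits into two analytic branches $is_\pm\zeta-d_\pm\zeta^2+o(\zeta^2)$, with $s_+\ne s_-$ real and $\Re d_\pm>0$.
\end{lemma}

\begin{proof}
On a fixed small polydisc about the origin, Weierstrass preparation writes $\cD$ as a monic cubic $p$ in $\Lambda$, times a factor bounded above and below. For $\cD_0$ the cubic is $p_0=\prod_j(\Lambda-\Lambda_j(\zeta))$, and the $\alpha_j$ are holomorphic because their values at $0$ are distinct. By \eqref{D} and the contour formulas for power sums of roots, $p=p_0+\delta p_1$, where $p_1$ has degree at most two in $\Lambda$ and converges uniformly as $\delta\to0$. Lagrange interpolation gives
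\begin{equation}\label{sec}
p=p_0\Big(1+\delta\sum_{j=1}^3\frac{r_j(\zeta)}{\Lambda-\Lambda_j(\zeta)}\Big),\qquad
r_j=\frac{p_1(\Lambda_j,\zeta)}{\prod_{i\ne j}(\Lambda_j-\Lambda_i)} .
\end{equation}
Since $p_1$ vanishes to second order at the origin, the $r_j$ are holomorphic at $\zeta=0$. By the maximum principle they converge uniformly as $\delta\to0$. For real $\zeta\ne0$ the limit is $-\Lambda^1$. So (K3) gives $\Re r_j\ge c_0>0$ for small real $\zeta$ and small $\delta$, including at $\zeta=0$ by continuity. By (ii), $\overline{\Lambda_j(\zeta)}=\Lambda_j(-\bar\zeta)$ and $\overline{r_j(\zeta)}=r_j(-\bar\zeta)$, so $r_j(0)$ is real. Thus
$$
p(\Lambda,0)=\Lambda^2\Big(\Lambda+\delta\sum_jr_j(0)\Big),
$$
which proves the assertions at $\zeta=0$ within the polydisc.

Suppose $p(\Lambda,\zeta)=0$ with $\Re\Lambda\ge0$ and $\zeta\ne0$ real and small. As $r_j\neq0$, the distance $\ell=\min_j|\Lambda-\Lambda_j|$ is positive, and
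\begin{equation}\label{root}
\sum_j\frac{r_j(\zeta)}{\Lambda-\Lambda_j(\zeta)}=-\frac1\delta .
\end{equation}
We have $\Re(\Lambda-\Lambda_j)\ge0$ and $r_j=r_j(0)+O(\zeta)$. Taking real parts gives $1/\delta\lesssim|\zeta|/\ell$, that is, $\ell\lesssim\delta|\zeta|$. The $\Lambda_j$ are at distance $\simeq|\zeta|$ from each other. So one term in \eqref{root} has modulus $\gtrsim1/(\delta|\zeta|)$ and the other two are $O(1/|\zeta|)$. This contradicts \eqref{root} once $|\zeta|$ is below a threshold independent of $\delta$.

To find the critical branches, put $\Lambda=i\zeta s$. Then \eqref{root} becomes
$$
\sum_j\frac{r_j(\zeta)}{s-\alpha_j(\zeta)}=-\frac{i\zeta}\delta .
$$
At $\zeta=0$ this has two simple real roots $s_\pm$. They interlace the $\alpha_j(0)$ and stay at distance $\gtrsim1$ from them. Implicit differentiation gives $s'(0)=i/(\delta A_\pm)+O(1)$, where $A_\pm=\sum_jr_j(0)(s_\pm-\alpha_j(0))^{-2}\simeq1$. Hence $d_\pm=1/(\delta A_\pm)+O(1)$ has positive real part.

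Finally, suppose there were zeros with $\Re\Lambda\ge0$ outside a fixed neighborhood of the origin, along a sequence $\delta\to0$. A subsequence would converge to a zero of $\cD_0$, which by (K2) is a simple nonzero eigenvalue. Near it, \eqref{D} gives $\Lambda=\Lambda^0(\zeta)+\delta\Lambda^1+o(\delta)$ with $\Lambda^0(\zeta)\in i\R$. This contradicts (K3).
\end{proof}

\subsection{Existence}
We first invert the linearized profile equation of KdV-KS. We claim that, for $f$ of mean zero and $s\in\R$, the problem
\begin{equation}\label{border}
-L^\delta_0v-\dot C H_\delta'=f,\qquad[v]=0,\qquad(v,\Pi H_\delta')=s
\end{equation}
has a unique solution $(v,\dot C)$, and that
$$
\|v\|_{H^{r+3}}+|\dot C|\lesssim\delta^{-1}(\|f\|_{H^{r-1}}+|s|).
$$

Take $S=\Lambda-L^\delta_0$, and let $\Sigma_0(\Lambda)$ be the restriction of $\Sigma$ to functions of mean zero. Then $\cD(\Lambda,0)=\Lambda\det\Sigma_0(\Lambda)$. In an orthogonal basis whose first vector is $\Pi H_\delta'$, the first column of $\Sigma_0(\Lambda)$ is $\Lambda\cR H_\delta'$. By Lemma~\ref{l:low}, the matrix obtained from $\Sigma_0(0)$ on replacing its first column by $\cR H_\delta'$ has determinant of size $\simeq\delta$. Its entries are bounded, so its inverse is $O(1/\delta)$. Now the first equation in \eqref{border} is equivalent to
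$$
\Sigma_0(0)\Pi v-\dot C\,\cR H_\delta'=\cR f,\qquad\Pi'v=B_\delta^{-1}\Pi'\big(f+\dot CH_\delta'+L^\delta_0\Pi v\big).
$$
The first of these, with the constraints, determines $(\Pi v,\dot C)$ with the claimed bound. In the second, we use the second bound of \eqref{high} for $f$ and the first for the smooth terms. This proves the claim.

Fix $r$ so large that $Z^{r+3}\subset C^{N(0)}$ uniformly in $\eps$. The derivative $\d_H\fq$ is $\frac12\eps^{-2}M^{-1}\cQ(0)$ at $\zeta=0$. Integrating \eqref{lwQ} along the segment from $0$ to $H_\delta$ gives, in $Z^r$ and for bounded $C$,
$$
\fq(H_\delta,C)=\tfrac12H_\delta^2-CH_\delta+H_\delta''+\delta(H_\delta'+H_\delta''')+O(\eps).
$$
Comparing $C_\delta$ with $C_\delta+1$ and using \eqref{q2}, we also get $\d_C\fq(H_\delta,C_\delta)=-H_\delta+O(\eps)$. Consider the map
$$
(H,C)\mapsto\big(\d_X\fq(H,C),\ (H-H_\delta,\Pi H_\delta')\big)
$$
from $Z^{r+3}\times\R$ to $Z^{r-1}\times\R$, with functions of mean zero on both sides. At $(H_\delta,C_\delta)$ its value is $O(\eps)$. By \eqref{lwQ} and \eqref{J}, its derivative there, conjugated by $J$, is within $O(\eps)$ of the operator in \eqref{border}. Its second derivative is bounded, by \eqref{q2}. Since $\eps\ll\delta^2$, the contraction principle yields a zero $(H,C)$, at which the derivative is invertible, with
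\begin{equation}\label{close}
\|H-H_\delta\|_{Z^{r+3}}+|C-C_\delta|\lesssim\eps/\delta .
\end{equation}

This wave is smooth. Indeed, the nearby mean-zero solutions of $\d_X\fq=0$ form a smooth curve parametrized by $(H,\Pi H_\delta')$. The translates $H(\cdot+X_0)$ lie on this curve, and their parameter is a smooth function of $X_0$ because $\Pi H_\delta'$ is smooth. So $X_0\mapsto H(\cdot+X_0)$ is smooth with values in $Z^{r+3}$, and $H\in C^\infty$. The velocity is then smooth by regularity for the Stokes system.

\subsection{Spectral stability}
We apply Lemma~\ref{l:lw}, with $r=0$, to the wave just constructed. The Schur complement of $V(\lambda)$ in $T(\lambda,\xi)$ is $\lambda+\eps\dz\,\cQ(\lambda)$. Hence the Floquet eigenvalues with $\Re\lambda\ge0$ or $|\lambda|<1$ correspond, with multiplicity, to the eigenvalues of
$$
\cS(\Lambda,\zeta)=J^{-1}M^{-1}\Big(\Lambda+\tfrac12\eps^{-2}\dz\,\cQ(2\eps^3\Lambda)\Big)J:\ H^3\to H^{-1}.
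$$
By \eqref{lwQ}, \eqref{close}, \eqref{J} and the bound on $M^{-1}-1$,
\begin{equation}\label{compare}
\cS=\Lambda-L^\delta_\zeta+O\big(\eps/\delta+\eps|\Lambda|\big):\ H^3\to H^{-1}.
\end{equation}
Let $\Re\Lambda\ge0$ and let $|\zeta|\le\pi/P$ be real. We consider three regimes, with $C_*$ a large constant fixed in the third.

\smallskip
{\it Low frequencies: $|\Lambda|\le\Lambda_*$.} Since $\eps/\delta\le\delta^{7/2}$, the family $\cS$ satisfies (i) on $\mathcal O$. It satisfies (ii) because the equations are real. By \eqref{noflux} it satisfies (iii), with $e=J^{-1}H'$. So Lemma~\ref{l:low} applies.

\smallskip
{\it Intermediate frequencies: $\Lambda_*\le|\Lambda|\le C_*\delta^{-3}$.} The error in \eqref{compare} is $O(C_*\delta^{3/2})$, which is $o(\delta)$. By Lemma~\ref{l:mid}, $\cS$ is injective.

\smallskip
{\it High frequencies: $|\Lambda|\ge C_*\delta^{-3}$.} Let $\mu=R\lambda$. We claim that
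\begin{equation}\label{symbol}
|\Lambda+3\delta\omega^4K_0(\eps\omega,\mu)|\gtrsim|\Lambda|+\delta\omega^4\la\eps\omega\ra^{-3}.
\end{equation}
If $|\Lambda|$ exceeds a large multiple of $\delta\omega^4\la\eps\omega\ra^{-3}$, this follows from the first bound in \eqref{K0}. Otherwise $|\mu|\lesssim\delta\eps^4|\Lambda|\lesssim\delta^2\la\eps\omega\ra$. The second bound in \eqref{K0} then gives $\Re K_0(\eps\omega,\mu)\gtrsim\la\eps\omega\ra^{-3}$, and \eqref{symbol} follows on taking real parts.

Put $\varpi=|\Lambda|\la\eps D\ra^3+\delta D^4$. By \eqref{lwK}--\eqref{lwG0}, $\cS v$ differs from $M^{-1}(\Lambda+3\delta D^4K_0(\eps D,\mu))v$ by a term whose $H^{-1}$ norm is at most a multiple of
$$
\|v\|_{H^2}+\eps\|v\|_{H^3}+\eps^2|\Lambda|\,\|\la\eps D\ra^2v\|_{L^2}
\ \lesssim\ \Big((\delta^3|\Lambda|)^{-1/4}+\frac\eps\delta+\eps\Big)\|\varpi v\|_{H^{-1}} .
$$
Here we used $|\Lambda|^{1/4}(\delta\omega^4)^{3/4}\le|\Lambda|+\delta\omega^4$ and $\eps\la\omega\ra\le\la\eps\omega\ra$. By \eqref{symbol}, the main term has norm $\gtrsim\|\varpi v\|_{H^{-1}}$. So $\cS$ is injective if $C_*$ is large and $\delta$ is small.

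\smallskip
Thus $(\lambda,\xi)=(0,0)$ is the only Floquet eigenvalue with $\Re\lambda\ge0$, which gives (D1). Lemma~\ref{l:low} gives (D3) and (H), and shows that the two critical branches satisfy $\Re\lambda\le-\theta\xi^2$ for small $\xi$. By Proposition~\ref{p:hf} and compactness, the rest of the spectrum lies at a positive distance from the imaginary axis. This gives (D2), and we have proved the following.

\begin{theorem}[Stable roll waves]\label{t:vertical}
Let $8.45<P<26.05$. There is $\delta_0>0$ with the following property. If $\gamma=0$, $R=\frac{15}4\delta\eps$ and $\sigma=6\delta/\eps$, with $0<\delta\le\delta_0$ and $0<\eps\le\delta^{9/2}$, then \eqref{ns} has a roll wave of period $P/\eps$ and mean thickness $1$, with
$$
\bar h(x)=1+\tfrac12\eps^2\big(H_\delta(\eps x)+O(\eps/\delta)\big),\qquad c=2+2\eps^2\big(C_\delta+O(\eps/\delta)\big),
$$
which satisfies {\rm(D1)--(D3)} and {\rm(H)}. It is therefore nonlinearly stable in the sense of Theorem~\ref{t:nonlinear}.
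\end{theorem}

For a given liquid, \eqref{Ka} and \eqref{scale} give $\delta^6=2(2/45)^3\,\mathrm{Ka}^3R$ and $\eps=\frac{6075}4\,\mathrm{Ka}^{-3}\delta^5$. So both conditions on $(\delta,\eps)$ hold as $R\to0$.

\begin{corollary}\label{c:kapitza}
For every $\mathrm{Ka}>0$ and $8.45<P<26.05$ there is $R_0>0$ such that, for $0<R<R_0$, the vertical film with Kapitza number $\mathrm{Ka}$ and Reynolds number $R$ carries a nonlinearly stable roll wave of mean thickness $1$ and wavelength $P\sqrt{5\sigma/(8R)}$.
\end{corollary}

\section{Discussion}\label{s:discussion}

Theorem~\ref{t:nonlinear} reduces the nonlinear stability of any roll wave of \eqref{ns} to the location of its Floquet eigenvalues in a compact set, as \cite{JZN,RZ1} do for the St.~Venant system. No slope condition appears, even in averaged form. The reason is that surface tension and viscosity together damp a surface mode of wave number $k$ at a rate proportional to $|k|$, which dominates the terms produced by the variation of the profile. For $\sigma=0$ this mechanism is absent and our proof does not apply. We expect that periodic gauges like those of \cite{RZ1} are then needed, and we do not know whether the corresponding averaged condition always holds.

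Our results concern planar perturbations only. Stability with respect to spanwise perturbations is a separate question. We have also not tracked how the basin of attraction of the waves of Theorem~\ref{t:vertical} shrinks with $\delta$ and $\eps$. Finally, we have verified the spectral conditions only for a vertical wall and small Reynolds number. Their verification for a given liquid at a general inclination, or for waves of large amplitude, remains open.

\end{document}
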